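\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{ithm}{Theorem}[section]
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\Drig}{D_{\mathrm{rig}}}
\newcommand{\Dcris}{D_{\mathrm{cris}}}
\newcommand{\DdR}{D_{\mathrm{dR}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
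\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\col}{col}

\title[Crossings on eigenvarieties]{Crossings of irreducible components of eigenvarieties at classical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The eigenvariety of a definite unitary group in $n$ variables is known to be singular at sufficiently critical classical points. We show that its irreducible components can cross there. For every prime $p$ and every composite $n$, we construct a classical point of regular weight, whose Galois representation is irreducible and is crystalline generic at $p$, which lies on several components. The number of these components is not bounded by any polynomial in $n$. Under the Taylor--Wiles hypotheses, we also determine exactly when a classical point with a self-twist lies on a component with that self-twist, and when it lies on a component without it.
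\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical eigenform of finite slope moves in a $p$-adic family. A basic question is whether this family is unique, that is, whether a classical point of an eigenvariety lies on a single irreducible component. For elliptic modular forms of weight at least $2$, uniqueness is due to Hida \cite{Hida} in the ordinary case, and Bella\"iche \cite{Bel12} showed under mild hypotheses that the eigencurve is smooth even at critical points. Components of the eigencurve do cross, but in weight one \cite{DG}, \cite{BD} or at non-classical points \cite{Pau}.

For definite unitary groups, the geometry at a classical point with irreducible Galois representation depends on a tuple of permutations called the critical type. Smoothness results were obtained by Chenevier \cite{Ch11} for trivial critical type, and by Bergdall \cite{Ber} for products of distinct simple transpositions, given the vanishing of an adjoint Selmer group. For all other critical types, Breuil--Hellmann--Schraen \cite{BHS3} proved under the Taylor--Wiles hypotheses that the eigenvariety is singular, although its local counterpart, the trianguline variety, is normal. These results do not say how many components pass through the point. At the singular endoscopic points found by Bella\"iche \cite{Bel08} the eigenvariety is still irreducible. Johansson--Ludwig \cite{JL} found several local components on eigenvarieties for $\mathrm{SL}_2$, which arise by gluing distinct points of the eigenvariety for $\GL_2$. As far as we know, it has remained open whether components of a unitary eigenvariety can cross at a classical point of regular weight with irreducible Galois representation.

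We prove here that they can, and that many of them can meet at the same point.

Let us describe the setting. Let $p$ be any prime. Let $F$ be a CM field which is unramified at all finite places over its maximal totally real subfield $F^+$, and in which $p$ splits completely. Let $Y$ be the eigenvariety of tame level $U^p$ of the definite unitary group in $n$ variables attached to $F/F^+$. By a \emph{generic classical point} $x\in Y$ we mean an irreducible automorphic representation $\rho$ of $\G_F=\Gal(\overline F/F)$, crystalline at $p$ with regular weights, together with an ordering $\varphi_{v,1},\dots,\varphi_{v,n}$ of its crystalline Frobenius eigenvalues at each place $v\mid p$ of $F^+$, such that $\varphi_{v,i}/\varphi_{v,j}\notin\{1,p\}$ for $i\neq j$. We say that $x$ satisfies the \emph{Taylor--Wiles hypothesis} if $p>2$ and $\bar\rho(\G_{F(\zeta_p)})$ is adequate in the sense of \cite[Def.~2.3]{Th12}.

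\begin{ithm}[Theorem \ref{thmCrossing}]\label{introA}
Let $\Lambda$ be a finite abelian group whose order divides $n$ and is smaller than $n$. For $U^p$ small enough, $Y$ has a generic classical point $x$ which lies on at least as many irreducible components as $\Lambda$ has subgroups. If $p>4n$, one can choose $x$ satisfying the Taylor--Wiles hypothesis.
\end{ithm}

Thus for every composite $n$ the eigenvariety can fail to be locally irreducible, and hence to be normal, at a generic classical point. For $n=2^{r+1}$ and $\Lambda=(\Z/2)^r$ one gets at least $2^{\lfloor r^2/4\rfloor}$ components. Our method gives no crossing when $n$ is prime.

We tell the components apart by their self-twists. A finite order character $\chi$ of $\G_F$ is a \emph{self-twist} of an irreducible component if $\rho_y\otimes\chi\simeq\rho_y$ at all its points $y$. Call $\chi$ \emph{split} if it is the restriction of a character of $\G_{F^+}$ which is trivial on the decomposition groups at $p$ and $\infty$. If $\chi$ is split and $\rho\simeq\rho\otimes\chi$, then the intertwining operator acts by a scalar on the eigenline of $\varphi_{v,i}$. We call this scalar the \emph{colour} of $i$ at $v$. Let $(u_v)_{v\mid p}$ be the critical type of $x$. The \emph{cycles} of a permutation $u\in\cS_n$ are its orbits, and its \emph{blocks} are the intervals obtained by cutting $\{1,\dots,n\}$ after each $i$ such that $u$ stabilises $\{1,\dots,i\}$.

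\begin{ithm}[Theorem \ref{thmCriterion}]\label{introB}
Let $x$ be a generic classical point, and let $\chi$ be a split character with $\rho\simeq\rho\otimes\chi$. The following hold for $U^p$ small enough.
\begin{enumerate}
\item Some component through $x$ has self-twist $\chi$ if and only if every cycle of every $u_v$ is monochromatic.
\item Assume the Taylor--Wiles hypothesis. All components through $x$ have self-twist $\chi$ if and only if every block of every $u_v$ is monochromatic.
\end{enumerate}
\end{ithm}

For $n=2$, cycles and blocks coincide, and one finds the familiar dichotomy: an ordinary CM point lies only on CM components, and a critical one lies on none. In higher rank they differ. The smallest example is $n=4$, with $u_v=(1\ 4)$ and colours $(+,-,-,+)$. The cycles are monochromatic but the unique block is not, so a component of automorphically induced forms meets a component without that self-twist.

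Components with a self-twist are obtained by interpolating automorphic induction, in the manner of \cite{Ch05}, \cite{Wh} and \cite{Maj}. The main point is to find a component without it. Suppose that $Y$ contains the companion point of $x$ in which the $i$-th and $(i+1)$-th weights at $v$ are exchanged. Take the divisor through this companion point on which the difference of these two weights is constant. By strong linkage, exchanging the two weights back moves the whole divisor to a subvariety of $Y$ through $x$. This device is due to Breuil--Hellmann--Schraen \cite[\S5]{BHS2}, who use it to produce tangent vectors on the trianguline variety. We use it to locate a component. At a very general point of the translated divisor, the $i$-th exterior power of the local $(\varphi,\Gamma)$-module has a rank one submodule of unexpectedly small weight. If $i$ and $i+1$ have different colours, this cannot happen on a component with self-twist $\chi$ (Proposition \ref{propKey}).

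For Theorem \ref{introA} we take $\rho$ induced from a Hecke character. Very critical points were already built in this way for $n=3$ by Hellmann--Hernandez--Schraen \cite{HHS}. The companion points that we need then come from families of Hecke characters. No patching is involved, which is why $p$ can be arbitrary.

\subsubsection*{Notation}
We fix an isomorphism $\overline\Q_p\simeq\mathbb C$. Rigid spaces are taken over a finite extension $L$ of $\Q_p$, which we enlarge whenever necessary. We write $\varepsilon$ for the cyclotomic character, to which we give Hodge--Tate weight $+1$. Characters of $\G_{\Q_p}$ are viewed as characters of $\Q_p^\times$, with $p$ corresponding to a geometric Frobenius. We write $z$ for the identity character of $\Q_p^\times$, $\nr(a)$ for the unramified character sending $p$ to $a$, and $\wt\delta$ for the derivative at $1$ of a character $\delta$. We write $\delta\sim\delta'$ if $\delta/\delta'\in z^\Z$.

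We denote by $\cR(\delta)$ the rank one $(\varphi,\Gamma)$-module over the Robba ring attached to $\delta$. Its Sen weight is $\wt\delta$. There is a non-zero map $\cR(\delta')\to\cR(\delta)$ if and only if $\delta'=z^m\delta$ with $m\in\Z_{\geq0}$ \cite[\S6.2]{KPX}. Finally, $\cS_n$ is the symmetric group, $s_i=(i\ i{+}1)$, and $\preceq$ is the Bruhat order. Note that $s_i\preceq u$ if and only if $i$ and $i+1$ lie in the same block of $u$.

\section{The eigenvariety and its companion points}

This section collects the properties of eigenvarieties that we need, and proves a strong linkage statement which requires no hypothesis on the residual representation.

\subsection{The eigenvariety}

Let $F$ be as in the introduction, with complex conjugation $c$. Such fields exist for every $p$: one can take $\Q(\sqrt{-q_1},\sqrt{-q_2})$ for suitable primes $q_1,q_2\equiv3\bmod 4$. The degree $[F^+:\Q]$ is even \cite[\S1]{NT}, so the set $S_p$ of places of $F^+$ above $p$ has at least two elements. For each place $v$ of $F^+$ split in $F$ we choose a place $\tilde v\mid v$ of $F$. For $v\in S_p$ we choose a decomposition group $\G_v\simeq\G_{\Q_p}$ at $\tilde v$, and we write $\rho_v=\rho|_{\G_v}$.

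Let $G$ be the unitary group in $n$ variables of \cite[\S1]{NT}. It is compact at infinity and quasi-split at all finite places, and we fix hyperspecial subgroups as in \emph{loc.\ cit.} A \emph{tame level} is a neat compact open subgroup $U^p=\prod_{v\nmid p}U_v$, together with a finite set $S\supseteq S_p$ of places split in $F$ outside which $U_v$ is the fixed hyperspecial subgroup. Shrinking $U^p$ may involve enlarging $S$.

We call an irreducible representation $\rho\colon\G_F\to\GL_n(\overline\Q_p)$ \emph{automorphic} if it is attached to a regular algebraic, conjugate self-dual, cuspidal representation $\Pi$ of $\GL_n(\A_F)$, with the normalisation $\rho^c\simeq\rho^\vee\varepsilon^{1-n}$. It has \emph{level} $U^p$ if $\Pi$ is unramified at $p$ and outside $S$, and $\Pi_{\tilde v}^{U_v}\neq0$ for $v\in S\setminus S_p$. Such a $\Pi$ descends to $G$. Conversely, an automorphic representation of $G$ with irreducible Galois representation has cuspidal base change \cite[Cor.~5.3, Thm.~5.4]{Lab}, \cite[\S1]{NT}.

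Let $H$ be the diagonal torus of $G_p=\prod_{v\in S_p}\GL_n(\Q_p)$ and $H_0$ its maximal compact subgroup. Let $N_0$ be the group of upper unipotent matrices with entries in $\Z_p$, and put $H^+=\{t\in H\mid tN_0t^{-1}\subseteq N_0\}$. Let $\widehat S$ be the space of continuous functions on $G(F^+)\backslash G(\A_{F^+}^\infty)/U^p$ with values in $L$, or in a finite extension of $L$. The monoid $H^+$ acts on $\widehat S^{N_0}$ by
\[
U_tf=[N_0:tN_0t^{-1}]^{-1}\sum_{\nu\in N_0/tN_0t^{-1}}\nu tf .
\]

Let $\fX$ be the rigid space of $n$-dimensional pseudocharacters of $\G_F$ unramified outside $S$ \cite{Ch14}. Let $\cT$ and $\cW$ be the spaces of characters of $H$ and of $H_0$. The \emph{eigenvariety} $Y=Y(U^p)$ is a reduced closed subspace of $\fX\times\cT$. It carries a pseudocharacter $T$, characters $\delta_{v,i}\colon\Q_p^\times\to\cO(Y)^\times$, and a weight map $\omega\colon Y\to\cW$. We write $\rho_y$ for the semisimple representation with trace $T_y$. A point has \emph{algebraic weight} $k=(k_{v,i})$ if the $k_{v,i}$ are integers and $\delta_{v,i}=z^{k_{v,i}}$ on $\Z_p^\times$.

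\begin{thm}[Chenevier, Emerton]\label{thmY}\leavevmode
\begin{enumerate}
\item There is a character $\delta^0$ of $H$, with $\wt\delta^0_{v,i}=i-1$, with the following property. The points $(T,\delta)$ of $Y$ correspond to the systems of eigenvalues occurring in the locally analytic vectors of $\widehat S^{N_0}$, where $T$ records the Hecke operators at the split places outside $S$, and $U_t$ acts by $(\delta\delta^0)(t)$.
\item $Y$ is equidimensional of dimension $\dim\cW$. Each point has a basis of affinoid neighbourhoods $V$ such that $\omega(V)$ is a connected affinoid open subset of $\cW$, over which each irreducible component of $V$ is finite and surjective.
\item Let $\rho$ be automorphic of level $U^p$, with Hodge--Tate weights $k_{v,1}>\dots>k_{v,n}$ at $\tilde v$. For any orderings $(\varphi_{v,i})_i$ of the Frobenius eigenvalues on the spaces $\Dcris(\rho_v)$, the point $(\tr\rho,(z^{k_{v,i}}\nr(\varphi_{v,i}))_{v,i})$ lies in $Y$. We call these points \emph{classical}.
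\item Let $V$ be as in (2), with $\rho_y$ irreducible for all $y\in V$. There is a constant $C_V$ with the following property. If $y\in V$ has algebraic weight $k$ with $k_{v,i}-k_{v,i+1}\geq C_V$ for all $v,i$, then $y$ is a generic classical point, and $\Drig(\rho_{y,v})$ has a triangulation of parameter $(\delta_{v,i}(y))_i$ for each $v$. We call these points \emph{very regular}.
\end{enumerate}
\end{thm}

\begin{proof}
See \cite[\S2.3]{Em06b} and \cite[Prop.~3.2.12]{Em06a} for the construction, and \cite[\S2.18]{NT}, \cite[\S4]{Ch11} and \cite[\S\S7.3, 7.5]{BC} for the properties. Part (4) is the small slope criterion, since slopes are bounded on $V$.
\end{proof}

Shrinking $U^p$ only adds irreducible components to $Y$. Suppose that $y$ has algebraic weight and that $\rho_y$ is irreducible. By a \emph{small neighbourhood} of $y$ we mean a neighbourhood $V$ as in (2) on which $T$ is the trace of a representation $\rho_V\colon\G_F\to\GL_n(\cO(V))$ with irreducible specialisations. These form a basis of neighbourhoods, because $\cO_{Y,y}$ is henselian \cite[Thm.~2.22]{Ch14}. The algebraic weights lying in any translate of an open cone are Zariski-dense in $\omega(V)$. Hence the very regular points are Zariski-dense in $V$.

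We call \emph{branch} an irreducible component of $V$ containing $y$. A branch lies in a unique irreducible component of $Y$ and is Zariski-dense in it. In particular the two have the same self-twists.

\begin{dfn}
Let $x=(\tr\rho,(z^{k_{v,i}}\nr(\varphi_{v,i})))$ be a generic classical point. For $w=(w_v)\in\cS_n^{S_p}$, put
\[
x_w=\bigl(\tr\rho,(z^{k_{v,w_v(i)}}\nr(\varphi_{v,i}))_{v,i}\bigr)\in\fX\times\cT .
\]
The ordering $(\varphi_{v,i})_i$ defines a triangulation of $\Drig(\rho_v)$ \cite[Prop.~2.4.1]{BC}. Its parameter is $(z^{k_{v,u_v(i)}}\nr(\varphi_{v,i}))_i$ for a unique $u_v\in\cS_n$. The tuple $u=(u_v)$ is the \emph{critical type} of $x$.
\end{dfn}

\subsection{Strong linkage}

The next result is the analogue for $Y$ of \cite[Thm.~5.5]{BHS2}, which concerns the patched eigenvariety. We give a direct proof.

\begin{prop}\label{propLinkage}
Let $(T,\delta)\in Y$, $v\in S_p$ and $1\leq a<b\leq n$. Assume that $m=\wt\delta_{v,b}-\wt\delta_{v,a}$ is a positive integer. Let $\delta'$ be obtained from $\delta$ by multiplying $\delta_{v,a}$ by $z^m$ and $\delta_{v,b}$ by $z^{-m}$. Then $(T,\delta')\in Y$.
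\end{prop}

\begin{proof}
Let $\alpha$ be the root $t\mapsto t_{v,a}/t_{v,b}$, so that $\delta'=\delta\alpha^m$. Put $\kappa=(\delta'\delta^0)|_{H_0}$, and let $\lambda$ be its derivative. We have $\lambda_{v,a}-\lambda_{v,b}+b-a=m$. Let $\mathfrak n$ and $\bar{\mathfrak n}$ be the upper and lower nilpotent subalgebras of $\mathfrak g=\operatorname{Lie}G_p$. By Verma's theorem \cite[Thm.~4.6]{Hum}, there is a non-zero $\theta\in U(\bar{\mathfrak n})$ of weight $-m\alpha$ whose image in the Verma module $U(\mathfrak g)/\mathcal J$ of highest weight $\lambda$ is killed by $\mathfrak n$. It follows that $\Ad(\nu)\theta-\theta\in\mathcal J$ for all $\nu\in N_0$.

Let $S_\kappa$ be the space of locally analytic $f\in\widehat S^{N_0}$ on which $H_0$ acts by $\kappa$. For $f\in S_\kappa$, $t\in H$ and $\nu\in N_0$, the vector $\nu tf$ is killed by $\mathcal J$. Therefore $\theta$ maps $S_\kappa$ to $S_{\kappa\alpha^{-m}}$, and
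\begin{equation}\label{eqTheta}
U_t\theta=\alpha(t)^{-m}\,\theta\, U_t\qquad(t\in H^+).
\end{equation}
The map $\theta$ also commutes with the Hecke operators outside $S$.

Let $\bar N$ be the lower unipotent subgroup, and $\bar N_r$ its subgroup of matrices congruent to $1$ modulo $p^r$. Since $U^p$ is neat, the Iwahori subgroup $\bar N_1H_0N_0$ acts freely on $G(F^+)\backslash G(\A_{F^+}^\infty)/U^p$, with finitely many orbits. So both $S_\kappa$ and $S_{\kappa\alpha^{-m}}$ are finite direct sums of copies of the space of locally analytic functions on $\bar N_1$. On each copy, $\theta$ acts as a left-invariant differential operator. Let $S_{\kappa,r}$ and $S_{\kappa\alpha^{-m},r}$ be the Banach subspaces of functions which are rigid analytic on each coset of $\bar N_r$. For $r$ large they are stable under all our Hecke operators, and $U=U_t$ is compact on them for $t=(\operatorname{diag}(p^{n-1},\dots,p,1))_v$ (see \cite[\S3]{Loe}).

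The algebra of polynomial functions on $\bar N$ is the graded dual of $U(\bar{\mathfrak n})$. On it, $\theta$ acts as the transpose of the injective map $X\mapsto X\theta$, hence surjectively. Polynomials are dense in the rigid analytic functions on each coset of $\bar N_r$. So the continuous map $\theta\colon S_{\kappa,r}\to S_{\kappa\alpha^{-m},r}$ has dense image.

For $r$ large, $S_{\kappa\alpha^{-m},r}$ contains an eigenvector for $(T,\delta)$, with $U$-eigenvalue $\beta\neq0$. By \eqref{eqTheta}, $\theta$ intertwines the Riesz projector of $U$ for $\alpha(t)^m\beta$ on the source with the one for $\beta$ on the target. The images of these projectors are finite-dimensional, so by density the first maps onto the second. A system of eigenvalues occurring in a quotient of a finite-dimensional module occurs in the module itself. By \eqref{eqTheta} again, $(T,\delta')$ occurs in $S_\kappa$.
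\end{proof}

\begin{cor}\label{corBruhat}
Let $x$ be a generic classical point. If $x_w\in Y$ and $w'\preceq w$, then $x_{w'}\in Y$.
\end{cor}

\begin{proof}
By induction we may assume that $w$ and $w'$ differ at a single place $v$, where $w_v=w'_v\cdot(a\ b)$ with $a<b$ and $w'_v(a)<w'_v(b)$. Apply Proposition \ref{propLinkage} to $x_w$ with $m=k_{v,w'_v(a)}-k_{v,w'_v(b)}$.
\end{proof}

\section{Components with self-twists}

We first describe the local Galois representations along a component with a self-twist. We then construct such components.

\subsection{Colours in families}

A triangulation $(D_i)$ of $D$ with parameter $(\delta_i)$ is \emph{strict} if $\Hom(\cR(\delta_i),D/D_{i-1})$ is one-dimensional for all $i$. This holds whenever $D$ is crystalline with distinct Frobenius eigenvalues.

\begin{thm}[Kedlaya--Pottharst--Xiao]\label{thmKPX}
Let $X$ be a reduced affinoid, $r$ a family of $d$-dimensional representations of $\G_{\Q_p}$ over $X$, and $\delta_1,\dots,\delta_d\colon\Q_p^\times\to\cO(X)^\times$ continuous characters. Assume that $\Drig(r_y)$ has a strict triangulation of parameter $(\delta_i(y))_i$ for all $y$ in a Zariski-dense subset. Then, for every $y\in X$:
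\begin{enumerate}
\item $\Drig(r_y)$ has a triangulation of parameter $(\delta'_i)_i$ with $\delta'_i\sim\delta_i(y)$;
\item the Sen weights of $r_y$ are the $\wt\delta_i(y)$;
\item for each $i$ there is a non-zero map $\cR(\delta_1(y)\cdots\delta_i(y))\to\bigwedge^i\Drig(r_y)$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is \cite[Thm.~6.3.13]{KPX}. Parts (2) and (3) hold on the dense subset, and they are Zariski-closed conditions. For (2), this is because the Sen polynomial has coefficients in $\cO(X)$. For (3), it is because the cohomology of a family is computed by a perfect complex in degrees $[0,2]$, compatibly with base change \cite[Thms.~4.4.3, 4.4.5]{KPX}.
\end{proof}

In particular, the theorem applies to $\rho_V|_{\G_v}$ on any small neighbourhood $V$.

Let $x$ be a generic classical point with representation $\rho$. Let $\chi$ be a character of order $d$, trivial on all the $\G_v$, such that $\rho\simeq\rho\otimes\chi$. Choose $a_\chi\in\GL_n(L)$ with
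\[
a_\chi\rho(g)a_\chi^{-1}=\chi(g)\rho(g)\quad(g\in\G_F),\qquad a_\chi^d=1 .
\]
Then $a_\chi$ commutes with $\rho_v$, so it acts on the $\varphi_{v,i}$-eigenline of $\Dcris(\rho_v)$ by a root of unity $\col_v(i)$. This is the \emph{colour} of $i$ at $v$. Another choice of $a_\chi$ multiplies all colours by the same scalar.

\begin{prop}\label{propColours}
Let $V$ be a sufficiently small neighbourhood of $x$, and let $C$ be a branch with self-twist $\chi$. For each $v\in S_p$ there is a decomposition $\rho_V|_{C,\G_v}=\bigoplus_\zeta r_\zeta$, which specialises at $x$ to the eigenspace decomposition of $a_\chi$ and has the following properties. For every $y\in C$, the Sen weights of $r_{\zeta,y}$ are the $\wt\delta_{v,i}(y)$ with $\col_v(i)=\zeta$. Moreover $\Drig(r_{\zeta,y})$ has a triangulation whose parameters are, up to $\sim$, the $\delta_{v,i}(y)$ with $\col_v(i)=\zeta$.
\end{prop}

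\begin{proof}
Let $Z$ be a component of $Y$ through $x$ with self-twist $\chi$. Over the local ring $\cO_{Z,x}$, the representations $\rho_V$ and $\rho_V\otimes\chi$ have the same trace and are residually absolutely irreducible. They are therefore conjugate by a matrix $a$ lifting $a_\chi$ \cite[Thm.~2.22]{Ch14}. The matrix $a^d$ is scalar, so by Hensel's lemma we can arrange $a^d=1$. There are only finitely many pairs $(Z,\chi)$, so for $V$ small enough all these matrices, and the relations they satisfy, are defined over $V\cap Z$. Let $r_\zeta$ be the $\zeta$-eigenspace of $a$ over $C$. It is stable under $\G_v$.

At a very regular point $y\in C$, each Frobenius eigenline lies in one of the $\Dcris(r_{\zeta,y})$. This defines a colouring of $\{1,\dots,n\}$ depending on $y$. Since $C$ is irreducible, one colouring $\col'$ occurs on a Zariski-dense set of such points. At these points the triangulation is compatible with the direct sum, so $\Drig(r_{\zeta,y})$ has a strict triangulation of parameter $(\delta_{v,i}(y))_{\col'(i)=\zeta}$. Theorem \ref{thmKPX} now gives the assertions with $\col'$ in place of $\col_v$. At $y=x$ it shows that the Frobenius eigenvalues on $\Dcris(r_{\zeta,x})$ are the $\varphi_{v,i}$ with $\col'(i)=\zeta$. The $\varphi_{v,i}$ are distinct, so $\col'=\col_v$.
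\end{proof}

\subsection{Automorphic induction}

We start with a standard construction of Hecke characters.

\begin{lem}\label{lemCharacter}
Let $F$ be as above, let $q\neq p$ be an odd prime, and let $e$ and $(h_v)_{v\in S_p}$ be integers. There is a character $\psi\colon\G_F\to\overline\Q_p^\times$ with $\psi\psi^c=\varepsilon^e$, unramified outside $pq$ and crystalline at $p$, such that $\psi_v$ has weight $h_v$ for all $v\in S_p$.
\end{lem}

\begin{proof}
Each $\tilde v$ defines a complex embedding of $F$, and these embeddings form a CM type. Put $\Psi_\infty(s)=\prod_v(s_v/|s_v|)^{2h_v-e}$ for $s\in F_\infty^\times$. Let $\eta$ be the quadratic idele class character of $F/F^+$, and let $K$ be the group of elements of $\widehat\cO_F^\times$ congruent to $1$ modulo $q$. On the open subgroup $F^\times\A_{F^+}^\times F_\infty^\times K$ of $\A_F^\times$, which has finite index, set
\[
\Psi(\beta ask)=\eta(a)^e\,\Psi_\infty(s).
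\]
To see that this is well defined, suppose $\beta ask=1$. Then $\beta/\beta^c$ is a root of unity congruent to $1$ modulo $q$, so it equals $1$. Hence $\beta$, $s$ and $k$ are fixed by $c$. As $\eta$ is unramified at the finite places, $\eta(a)=\prod_v\operatorname{sign}(s_v)$, and so $\eta(a)^e\Psi_\infty(s)=1$. Extend $\Psi$ to $\A_F^\times$. Then $\Psi\Psi^c=1$, and we take for $\psi$ the $p$-adic character attached to the algebraic character $\Psi|\cdot|^{e/2}$.
\end{proof}

Let $F'^+/F^+$ be a totally real abelian extension of degree $d$, in which $p$ splits completely and which is ramified only at places split in $F$. Put $F'=FF'^+$ and suppose that $n=dm$. The field $F'$ satisfies the same assumptions as $F$, and we take as its chosen places those above the $\tilde v$. Let $Y'$ be the eigenvariety in $m$ variables for $F'$, of a tame level $U'^p$ whose set of bad places lies above places of $F^+$ split in $F$.

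Using Lemma \ref{lemCharacter} with a prime $q$ split completely in $F$, fix a character $\mu$ of $\G_F$ such that $\mu\mu^c=\varepsilon^{m-n}$ and all the $\mu_v$ are unramified. If $\sigma$ is a representation of $\G_{F'}$, we write $\Ind(\sigma\mu)$ for the representation of $\G_F$ induced by $\sigma\otimes\mu|_{\G_{F'}}$.

\begin{lem}\label{lemInduction}
There is a tame level $U^p$ with the following property. If $\sigma$ is automorphic of level $U'^p$ and $\Ind(\sigma\mu)$ has distinct Hodge--Tate weights at each $\tilde v\mid p$, then $\Ind(\sigma\mu)$ is automorphic of level $U^p$.
\end{lem}

\begin{proof}
The $\Gal(F'/F)$-conjugates of $\sigma$ have different weights, so the induced representation is irreducible. Twist the cuspidal representation attached to $\sigma$ by the unitary part of the Hecke character attached to $\mu$. Then induce it along a tower of cyclic extensions from $F'$ to $F$ \cite[Ch.~3, Thm.~6.2]{AC}, \cite{Hen}. The infinitesimal character stays regular, so the representation stays cuspidal at each step. The result $\Pi$ is regular algebraic, and it is conjugate self-dual because $c$ commutes with $\Gal(F'/F)$. Comparing Satake parameters shows that it is attached to $\Ind(\sigma\mu)$.

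Let $S$ contain $S_p$, the places below the bad places of $U'^p$, and the places where $F'^+$ or $\mu$ ramify. Then $\Pi$ is unramified at $p$ and outside $S$. At the remaining places, the representations of level $U'^p$ lie in finitely many Bernstein components. So their Langlands parameters have finitely many restrictions to inertia, and the same holds after induction. Thus $\Pi_{\tilde v}$ lies in a finite set of Bernstein components independent of $\sigma$. For $U_v$ small enough, all irreducible representations in these components have non-zero $U_v$-invariants.
\end{proof}

A \emph{shuffle} is the choice, for each $v\in S_p$, of a bijection
\[
\iota_v\colon\{\text{places $w$ of $F'$ above }\tilde v\}\times\{1,\dots,m\}\longrightarrow\{1,\dots,n\}
\]
which is increasing in the second variable. Given a shuffle and a point $y'\in Y'$ with characters $\delta'_{w,j}$, we define $\Ind(y')=(\tr\Ind(\rho_{y'}\mu),\delta)\in\fX\times\cT$ by $\delta_{v,\iota_v(w,j)}=\delta'_{w,j}\mu_v$.

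\begin{prop}\label{propInduction}
Let $U^p$ be as in Lemma \ref{lemInduction}. Let $x'\in Y'$ be a point of algebraic weight with $\rho_{x'}$ irreducible.
\begin{enumerate}
\item The point $\Ind(x')$ lies in $Y$.
\item Assume that the weights of $\Ind(x')$ at each $v$ are distinct, and let $Z'$ be a component of $Y'$ through $x'$. There is a component $Z$ of $Y$ through $\Ind(x')$ such that a finite order character $\chi$ of $\G_F$ is a self-twist of $Z$ if and only if $\chi|_{\G_{F'}}$ is a self-twist of $Z'$.
\end{enumerate}
\end{prop}

\begin{proof}
On a small neighbourhood $V'$ of $x'$, the map $\Ind\colon V'\to\fX\times\cT$ is a morphism. Consider the very regular points $y'\in V'$ whose shuffled weights are strictly decreasing at each $v$. They are Zariski-dense in $V'$, since the cone of such weights is open and non-empty. For such $y'$, the point $\Ind(y')$ is a classical point of $Y$, by Lemma \ref{lemInduction} and Theorem \ref{thmY}(3). As $Y$ is closed, $\Ind$ maps $V'$ into $Y$. This proves (1).

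Let $C'\subseteq Z'$ be a branch at $x'$. Its image lies in some component $Z$ of $Y$. The shuffle identifies the two weight spaces, so $C'\to Z$ has finite fibres and $\dim C'=\dim Z$. The image is therefore Zariski-dense in $Z$. Consequently, if $\chi|_{\G_{F'}}$ is a self-twist of $Z'$, then $\chi$ is a self-twist of $Z$.

Conversely, let $\chi$ be a self-twist of $Z$, and let $y'\in C'$. Restricting to $\G_{F'}$ gives $\rho_{y'}\otimes\chi\simeq\rho_{y'}^\gamma$ for some $\gamma\in\Gal(F'/F)$. If $V'$ is small enough, the conjugates $\rho_{y'}^\gamma$ have pairwise disjoint sets of Sen weights on $\G_v$, by Theorem \ref{thmKPX}(2). Twisting by $\chi$ does not change Sen weights, so $\gamma=1$. Hence $\chi|_{\G_{F'}}$ is a self-twist of $C'$, and so of $Z'$.
\end{proof}

\section{Irreducible components through a classical point}

We now come to the two main theorems. We keep the notation of the previous sections.

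\subsection{Statement of the results}

\begin{thm}\label{thmCrossing}
Let $\Gamma$ be an abelian group of order $n$, and let $\gamma_0\in\Gamma$ be non-trivial. For $U^p$ small enough, there is a generic classical point $x\in Y$ which lies on pairwise distinct irreducible components $Z_\Delta$, indexed by the subgroups $\Delta\subseteq\Gamma$ containing $\gamma_0$. If $p>4n$, then $x$ satisfies the Taylor--Wiles hypothesis.
\end{thm}

Theorem \ref{introA} is the case where $\Gamma$ is the product of $\Lambda$ and a cyclic group generated by $\gamma_0$.

\begin{thm}\label{thmCriterion}
Let $x$ be a generic classical point with representation $\rho$ and critical type $u$. Let $\chi$ be a split character with $\rho\simeq\rho\otimes\chi$. The following hold for $U^p$ small enough.
\begin{enumerate}
\item Some component through $x$ has self-twist $\chi$ if and only if $\col_v$ is constant on the cycles of $u_v$ for all $v$.
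\item Assume the Taylor--Wiles hypothesis. All components through $x$ have self-twist $\chi$ if and only if $\col_v$ is constant on the blocks of $u_v$ for all $v$.
\end{enumerate}
\end{thm}

Both theorems rest on the proposition of the next subsection.

\subsection{Components attached to companion points}

Let $I$ be a subset of $S_p\times\{1,\dots,n-1\}$ which never contains both $(v,i)$ and $(v,i+1)$. Let $s_I\in\cS_n^{S_p}$ be the product of the corresponding simple transpositions, which commute with each other.

\begin{prop}\label{propKey}
Let $x$ be a generic classical point such that $x_{s_I}\in Y$. There is an irreducible component $Z$ through $x$ with the following property. If $\chi$ is a self-twist of $Z$ which is trivial on all the $\G_v$, then its colours satisfy $\col_v(i)=\col_v(i+1)$ for all $(v,i)\in I$.
\end{prop}

\begin{proof}
For $(v,i)\in I$ put $m_{v,i}=k_{v,i}-k_{v,i+1}>0$. Let $\jmath$ be the automorphism of $\fX\times\cT$ which multiplies $\delta_{v,i}$ by $z^{m_{v,i}}$ and $\delta_{v,i+1}$ by $z^{-m_{v,i}}$ for each $(v,i)\in I$. Thus $\jmath(x_{s_I})=x$.

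Let $V$ be a small neighbourhood of $x$ as in Proposition \ref{propColours}, and $V_1$ a small neighbourhood of $x_{s_I}$. Consider the reduced closed subspace of $V_1$ defined by
\[
\wt\delta_{v,i+1}-\wt\delta_{v,i}=m_{v,i}\qquad((v,i)\in I).
\]
By Proposition \ref{propLinkage}, applied once for each element of $I$, the map $\jmath$ sends this subspace into $Y$. After shrinking $V_1$, it sends it into $V$. Let $E$ be an irreducible component of this subspace through $x_{s_I}$. Then $\jmath(E)$ lies in some branch $C$ at $x$. We claim that the component $Z$ containing $C$ has the required property.

We first choose a very general point of $\jmath(E)$. Let $\A_I$ be the affine space of tuples $(\lambda_{v,i})$ such that $\lambda_{v,i}-\lambda_{v,i+1}=m_{v,i}$ for $(v,i)\in I$. The map $(\wt\delta_{v,i})\colon\jmath(E)\to\A_I$ has finite fibres, and $\dim E\geq\dim\cW-|I|=\dim\A_I$. So a non-constant affine function on $\A_I$ remains non-constant on $\jmath(E)$. Moreover, for $(v,i)\in I$, the condition $\delta_{v,i}\sim\delta_{v,i+1}$ on $\jmath(E)$ means $\delta_{v,i}=z^{m_{v,i}}\delta_{v,i+1}$. This is a closed condition, and it fails at $x$ because $\varphi_{v,i}\neq\varphi_{v,i+1}$. An irreducible affinoid is not the union of countably many proper Zariski-closed subsets, by Noether normalisation and Baire's theorem. Hence there is a point $y_1\in E$ such that $y=\jmath(y_1)$ satisfies:
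\begin{enumerate}
\item[(a)] no linear form with integer coefficients which is non-constant on $\A_I$ takes an integer value at $(\wt\delta_{v,i}(y))_{v,i}$;
\item[(b)] $\delta_{v,i}(y)\not\sim\delta_{v,i+1}(y)$ for all $(v,i)\in I$.
\end{enumerate}

Let $\chi$ be a self-twist of $Z$ trivial on the $\G_v$. Suppose that $\col_v(i)\neq\col_v(i+1)$ for some $(v,i)\in I$. For a subset $J\subseteq\{1,\dots,n\}$ with $i$ elements, put $\delta_J=\prod_{j\in J}\delta_{v,j}(y)$. Call \emph{type} of $J$ the number of its elements of each colour. The two sets
\[
J_0=\{1,\dots,i\},\qquad J_1=\{1,\dots,i-1,i+1\}
\]
have different types. Every pair $\{j,j+1\}$ with $(v,j)\in I$ and $j\neq i$ is either contained in $J_0$ or disjoint from it. So (a) gives
\begin{equation}\label{eqIntegral}
\wt\delta_J-\wt\delta_{J_0}\in\Z\quad\Longrightarrow\quad J\in\{J_0,J_1\}.
\end{equation}

Let $D=\Drig(\rho_{y,v})$. The decomposition of Proposition \ref{propColours} induces a decomposition $\bigwedge^iD=\bigoplus_{\mathbf a}D_{\mathbf a}$ indexed by types, where $D_{\mathbf a}=\bigotimes_\zeta\bigwedge^{a_\zeta}\Drig(r_{\zeta,y})$. The Sen weights of $D_{\mathbf a}$ are the $\wt\delta_J$ for $J$ of type $\mathbf a$. It has a triangulation whose parameters are, up to $\sim$, the $\delta_J$ for the same sets $J$.

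The points $y_1$ and $y$ have the same Galois representation. The product of the first $i$ characters of $y_1$ at $v$ is $z^{-m_{v,i}}\delta_{J_0}$. By Theorem \ref{thmKPX}(3), applied on $V_1$, there are a type $\mathbf a$ and a non-zero map
\[
f\colon\cR(z^{-m_{v,i}}\delta_{J_0})\longrightarrow D_{\mathbf a}.
\]
It induces a non-zero map to some graded piece of the triangulation of $D_{\mathbf a}$. Hence $\delta_J\sim\delta_{J_0}$ for some $J$ of type $\mathbf a$. By \eqref{eqIntegral} and (b) we have $J=J_0$, so $\mathbf a$ is the type of $J_0$.

The saturation of the image of $f$ is isomorphic to $\cR(z^{-m_{v,i}-m'}\delta_{J_0})$ for some $m'\geq0$. Its Sen weight is a Sen weight of $D_{\mathbf a}$. Thus
\[
\wt\delta_{J'}=\wt\delta_{J_0}-m_{v,i}-m'
\]
for some $J'$ of the same type as $J_0$. By \eqref{eqIntegral}, and since $J_1$ has a different type, $J'=J_0$. This contradicts $m_{v,i}>0$.
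\end{proof}

\subsection{Proof of Theorem \ref{thmCrossing}}

\subsubsection*{Step 1: the point}
Write $\Gamma\simeq\prod_j\Z/n_j$. Choose distinct primes $\ell_j$ which split completely in $F(\zeta_{2n},p^{1/n})$. The subfield of degree $n_j$ of $\Q(\zeta_{\ell_j})$ is real, and $p$ splits completely in it. Let $M^+$ be the compositum of $F^+$ with these subfields, and let $M=FM^+$. Since $F$ is unramified at the $\ell_j$, we have $\Gal(M/F)\simeq\Gamma$. The extension $M^+/F^+$ is ramified only at places split in $F$. Fix an odd prime $q\neq p$ which splits completely in $M$. All auxiliary characters below are chosen unramified outside $pq$.

Enumerate $\Gamma=\{\gamma_1,\dots,\gamma_n\}$ with $\gamma_1=1$ and $\gamma_n=\gamma_0$. Put $k_i=2(n-i)$, and let $u$ be the transposition $(1\ n)$. The group $\Gamma$ acts simply transitively on the places of $M$ above each $\tilde v$. So Lemma \ref{lemCharacter}, applied to $M$, gives a character $\psi$ of $\G_M$ with $\psi\psi^c=\varepsilon^{1-n}$ and
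\[
\psi^{\gamma_i}|_{\G_v}=z^{k_{u(i)}}\nr(\varphi_{v,i})\qquad(v\in S_p,\ 1\leq i\leq n)
\]
for some $\varphi_{v,i}\in L^\times$. The valuation of $\varphi_{v,i}$ is $-k_{u(i)}$, so $\varphi_{v,i}/\varphi_{v,j}\notin\{1,p\}$ for $i\neq j$.

By Lemma \ref{lemInduction}, the representation $\rho=\Ind_{\G_M}^{\G_F}\psi$ is automorphic. With the orderings $(\varphi_{v,i})_i$, it defines a generic classical point $x\in Y$ for $U^p$ small enough. Since $\rho_v=\bigoplus_i\psi^{\gamma_i}|_{\G_v}$, its critical type is $u$ at every place.

\subsubsection*{Step 2: descent to an intermediate field}
Let $\Delta\subseteq\Gamma$ be a subgroup containing $\gamma_0$, of order $m$. Put $F'=M^\Delta$, choose $\mu$ as in \S3.2, and let $\sigma=\Ind_{\G_M}^{\G_{F'}}(\psi\mu^{-1})$. Then $\rho=\Ind(\sigma\mu)$, and $\sigma$ is automorphic by Lemma \ref{lemInduction} applied to $M/F'$.

The places of $F'$ above $\tilde v$ correspond to the cosets $P$ of $\Delta$. The restriction of $\sigma$ at such a place is $\bigoplus_{\gamma_i\in P}\psi^{\gamma_i}\mu^{-1}|_{\G_v}$. We order the summands by increasing $i$. This defines both a shuffle and a generic classical point $x'\in Y'$ with representation $\sigma$, for $U'^p$ small enough.

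As $\gamma_1$ and $\gamma_n$ both lie in $\Delta$, the permutation $u$ preserves each set $\{i\mid\gamma_i\in P\}$. The weights of $\sigma$ at the place $P$ are therefore the $k_i$ with $\gamma_i\in P$, and it follows that $\Ind(x')=x$. Let $w_v$ be the place above $\tilde v$ corresponding to $P=\Delta$. The critical type $u'$ of $x'$ is the transposition $(1\ m)$ at each $w_v$, and is trivial at the other places.

\subsubsection*{Step 3: companion points}
Let $\mu'$ be a character of $\G_{F'}$ chosen as in \S3.2 for the extension $M/F'$. The character $\psi(\mu\mu')^{-1}$ is conjugate self-dual, and it defines a classical point of the eigenvariety in one variable for $M$. For this eigenvariety, every ordering of the places is a shuffle. With the ordering of Step 2, the induced point has representation $\sigma$, and its characters are the $\psi^{\gamma_i}\mu^{-1}|_{\G_v}$. These are the parameters of the triangulations of $x'$, so the induced point is $x'_{u'}$. By Proposition \ref{propInduction}(1), we have $x'_{u'}\in Y'$ for $U'^p$ small enough.

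Choose two distinct places $v_1,v_2\in S_p$, and put
\[
I=\{(w_{v_1},j)\mid 1\leq j<m,\ j\text{ odd}\}\cup\{(w_{v_2},j)\mid 1\leq j<m,\ j\text{ even}\}.
\]
The expression $(1\ m)=s_1\cdots s_{m-1}\cdots s_1$ is reduced, so $s_I\preceq u'$. By Corollary \ref{corBruhat}, $x'_{s_I}\in Y'$.

\subsubsection*{Step 4: the components}
Let $Z'$ be the component of $Y'$ through $x'$ given by Proposition \ref{propKey}. Let $\chi$ be a character of $\Delta=\Gal(M/F')$. It is trivial on the decomposition groups at $p$, and $\sigma\simeq\sigma\otimes\chi$. For a suitable normalisation, the intertwining operator acts on the summand $\psi^{\gamma}\mu^{-1}$ of $\sigma|_{\G_M}$ by $\chi(\gamma)^{\pm1}$, with a sign independent of $\gamma\in\Delta$. So at both $w_{v_1}$ and $w_{v_2}$, the sequence of colours is the sequence of the $\chi(\gamma_i)^{\pm1}$ for $\gamma_i\in\Delta$, taken by increasing $i$.

If $\chi$ is a self-twist of $Z'$, Proposition \ref{propKey} shows that any two consecutive terms of this sequence are equal. Then $\chi$ is trivial. Thus no non-trivial character of $\Delta$ is a self-twist of $Z'$.

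Proposition \ref{propInduction}(2) now gives, for $U^p$ small enough, a component $Z_\Delta$ of $Y$ through $x$ with the following property: a character of $\Gamma$ is a self-twist of $Z_\Delta$ if and only if it is trivial on $\Delta$. There are finitely many $\Delta$, so a single $U^p$ works for all of them. Since $Z_\Delta$ determines $\Delta$, these components are pairwise distinct.

\subsubsection*{Step 5: the residual representation}
Assume $p>4n$, and let $1\neq\gamma\in\Gamma$. For $\gamma'\in\Gamma$, the character $\bar\psi^{\gamma\gamma'}/\bar\psi^{\gamma'}$ restricts to $\bar\varepsilon^{\,e(\gamma')}$ on the inertia subgroup of $\G_v$, where $e(\gamma')$ is the difference of the weights. The integers $e(\gamma')$ are non-zero, have sum zero, and satisfy $|e(\gamma')|\leq2n-2$. So they are not all congruent modulo $p-1$.

It follows that $\bar\psi^\gamma/\bar\psi$ is not a power of $\bar\varepsilon$. The conjugates of $\bar\psi$ therefore remain distinct on $\G_{M(\zeta_p)}$. They are permuted transitively by $\Gal(M(\zeta_p)/F(\zeta_p))=\Gamma$, so $\bar\rho|_{\G_{F(\zeta_p)}}$ is absolutely irreducible. Its image is adequate because $p\geq2(n+1)$, by the theorem of Guralnick--Herzig--Taylor--Thorne in the appendix of \cite{Th12}. \qed

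\begin{rem}
These crossings do not come from level raising. Let $v\in S\setminus S_p$. If the monodromy operator at $\tilde v$ \cite[\S7.8]{BC} were non-zero on a branch at $x$, two Frobenius eigenvalues would have ratio $|\cO_F/\tilde v|$ at every point of that branch. This is impossible at $x$, where they all have the same complex absolute value. So near $x$ the inertia group at $\tilde v$ acts through a finite quotient, with constant character.
\end{rem}

\subsection{Proof of Theorem \ref{thmCriterion}}

\subsubsection*{Proof of (1)}
Let $\rho_v=\bigoplus_\zeta r_\zeta$ be the eigenspace decomposition of $a_\chi$. The triangulation of $x$ is compatible with it, so the weights of $r_\zeta$ are the $k_{v,u_v(i)}$ with $\col_v(i)=\zeta$. If a component through $x$ has self-twist $\chi$, Proposition \ref{propColours} shows that they are also the $k_{v,i}$ with $\col_v(i)=\zeta$. Hence $u_v$ preserves each colour class.

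Conversely, assume that every $u_v$ preserves the colour classes. Let $F'$ be the field cut out by $\chi$. As $\chi$ is split, and unramified wherever $\rho$ is, $F'$ is of the form considered in \S3.2. Let $\Pi$ be the cuspidal representation attached to $\rho$. Since $\Pi\simeq\Pi\otimes\chi$, it is induced from a cuspidal representation $\Pi'$ over $F'$, unique up to conjugation by $\Gal(F'/F)$ \cite[Ch.~3, Thm.~4.2]{AC}, \cite{Hen}.

The representation $\Pi'^{c,\vee}$ also induces $\Pi$, so it is a conjugate of $\Pi'$. By the purity lemma \cite[Lem.~4.9]{Clo}, it has the same infinitesimal character as $\Pi'$. The conjugates of $\Pi'$ have distinct infinitesimal characters because $\Pi$ is regular. Hence $\Pi'^{c,\vee}\simeq\Pi'$. It follows that $\rho=\Ind(\sigma\mu)$, where $\sigma$ is automorphic of some level $U'^p$ as in \S3.2.

The $r_\zeta$ are the restrictions of $\sigma\mu$ at the places of $F'$ above $\tilde v$. Enumerating each colour class in increasing order defines a shuffle, as well as a classical point $x'\in Y'$ with representation $\sigma$. By our assumption the weights of $r_\zeta$ are the $k_{v,i}$ with $\col_v(i)=\zeta$, so $\Ind(x')=x$. Since $\chi|_{\G_{F'}}$ is trivial, Proposition \ref{propInduction}(2) gives a component through $x$ with self-twist $\chi$.

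\subsubsection*{Proof of (2): some block is not monochromatic}
In this case there is a pair $(v,i)$ with $s_i\preceq u_v$ and $\col_v(i)\neq\col_v(i+1)$. Under the Taylor--Wiles hypothesis and for $U^p$ small enough, the companion point $x_u$ lies in $Y$ by \cite[Thm.~1.3]{BHS3}. Corollary \ref{corBruhat} gives $x_{s_I}\in Y$ for $I=\{(v,i)\}$. By Proposition \ref{propKey}, some component through $x$ does not have self-twist $\chi$.

\subsubsection*{Proof of (2): all blocks are monochromatic}
We use two further known results.

The first is local \cite[\S\S3.1, 3.4, 3.5, 3.7]{BHS3}. Consider the deformations $r_A$ of $\rho_v$ to local artinian $L$-algebras such that $\Drig(r_A)[1/t]$ has a triangulation lifting the one defined by $x$. They form a closed subfunctor of the deformation functor of $\rho_v$. This subfunctor contains the deformations coming from the trianguline variety at the image of $x$. It therefore contains those coming from artinian quotients of $\cO_{Y,x}$, since a small neighbourhood of $x$ maps to the trianguline variety by density of the very regular points. For such an $r_A$, Fontaine's operator $\nu$ on $D_{\mathrm{pdR}}(r_A)$ preserves both the Hodge flag and the flag induced by the triangulation.

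For the first order deformation with class $\xi$, the operator $\nu$ is given by an endomorphism $N_v(\xi)$ of $\DdR(\rho_v)$. Up to sign, $N_v$ is the natural linear map
\[
H^1(\G_v,\ad\rho)\longrightarrow H^1(\G_v,B_{\mathrm{dR}}\otimes\ad\rho)\simeq\End\DdR(\rho_v),
\]
whose kernel is $H^1_g(\G_v,\ad\rho)$.

The second result is Thorne's theorem \cite{Th22} that $H^1_f(F^+,\ad\rho)=0$ if $\rho|_{\G_{F(\zeta_{p^\infty})}}$ is irreducible. (Under the Taylor--Wiles hypothesis the vanishing is due to Allen \cite{All}.) The irreducibility holds here, because an adequate group is irreducible and has no quotient of order $p$. Moreover, $H^1_f=H^1_g$ at the places above $p$ since $x$ is generic, and $H^1_f=H^1$ at the other finite places since $\Pi$ is generic \cite[\S1]{All}.

Let $\cD$ be the functor of deformations of $\rho$ to local artinian $L$-algebras which are unramified outside $S$. No polarisation is imposed. It is pro-representable, and it has the two automorphisms
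\[
\tau(\rho_A)=\rho_A\otimes\chi,\qquad\iota(\rho_A)=(\rho_A^c)^\vee\varepsilon^{1-n}.
\]
Since $\chi^c=\chi$, we have $\iota\tau\iota=\tau^{-1}$, so they generate a finite group. Let $\cD'\subseteq\cD$ be the closed subfunctor on which both $\rho_A$ and $\iota(\rho_A)$ satisfy the above local condition for all $v\in S_p$. On local deformations, $\tau$ acts through the automorphism $a_\chi^{\pm1}$ of $\rho_v$, which preserves the triangulation. So $\cD'$ is stable under $\tau$ and $\iota$. Let $\mathfrak t$ be its tangent space. We claim that
\begin{equation}\label{eqFixed}
\mathfrak t^{\iota}\subseteq\mathfrak t^{\tau}.
\end{equation}

Let $\xi\in\mathfrak t^\iota$. It is a class in $H^1(F^+,\ad\rho)$. Fix $v\in S_p$, and let $0=j_0<j_1<\dots<j_s=n$ be the integers at which $\{1,\dots,n\}$ is cut into the blocks of $u_v$. Let $\mathcal F_j\subseteq\DdR(\rho_v)$ be spanned by the first $j$ Frobenius eigenlines, and let $\mathcal H_j$ be the step of codimension $j$ of the Hodge flag. The subspace $\mathcal F_{j_b}$ has weights $k_{v,1},\dots,k_{v,j_b}$, which means that it is complementary to $\mathcal H_{j_b}$. Therefore
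\[
\DdR(\rho_v)=\bigoplus_{b=1}^s\bigl(\mathcal F_{j_b}\cap\mathcal H_{j_{b-1}}\bigr).
\]
Both $N_v(\xi)$ and $a_\chi$ preserve each summand. The $b$-th summand is isomorphic to $\mathcal F_{j_b}/\mathcal F_{j_{b-1}}$, on which $a_\chi$ is a scalar because the block is monochromatic. So $N_v(\xi)$ commutes with $a_\chi$. In other words, $N_v(\tau^j\xi)=N_v(\xi)$ for all $j$.

Let $\xi_1$ be the average of the $\tau^j\xi$. It is fixed by $\iota$, and $N_v(\xi-\xi_1)=0$ for all $v\in S_p$. Hence $\xi-\xi_1\in H^1_f(F^+,\ad\rho)=0$. This proves \eqref{eqFixed}.

Finally, let $R$ be the ring pro-representing $\cD'$. Choose a section of $\mathfrak m_R\to\mathfrak m_R/\mathfrak m_R^2$ which is equivariant for the finite group $\langle\tau,\iota\rangle$. It gives equivariant injections $\cD'(A)\hookrightarrow\mathfrak t\otimes_L\mathfrak m_A$. By \eqref{eqFixed}, every point of $\cD'(A)$ fixed by $\iota$ is fixed by $\tau$. This applies to the deformations coming from artinian quotients of $\cO_{Y,x}$, which are conjugate self-dual. Hence $T=\chi T$ in $\cO_{Y,x}$, and every component through $x$ has self-twist $\chi$. \qed

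\end{document}
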